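# No thermal blow-up in the plane: global strong solutions in thermoviscoelasticity and a density-only criterion for Navier–Stokes–Fourier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two-dimensional Kelvin–Voigt thermoviscoelasticity with constant heat capacity has a unique global strong solution for data of any size. The material may be anisotropic and the stored energy nonconvex. We also prove that a strong solution of the two-dimensional compressible Navier–Stokes–Fourier system, with constant coefficients and positive bulk viscosity, can break down only if its density becomes unbounded. Both results follow from one monotonicity formula for the heat equation.

## 1. Introduction

Throughout, $\Omega\subset\mathbb R^2$ is a bounded connected domain with smooth boundary. We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, $\int$ for $\int_\Omega dx$, and $Du=\frac12(\nabla u+\nabla u^\top)$.

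### 1.1. Solids

A Kelvin–Voigt solid with displacement $u$, temperature $\theta$ and free energy $W(Du)+\theta\Phi(Du)-c\,\theta(\log\theta-1)$ obeys

$$
\begin{aligned}
u_{tt}&=\operatorname{div}\big(\mathbb V Du_t+W'(Du)+\theta\,\Phi'(Du)\big),\\
c\,\theta_t-\kappa\Delta\theta&=\mathbb V Du_t:Du_t+\theta\,\Phi'(Du):Du_t,
\end{aligned}\tag{1}
$$

with $u=0$ and $\partial_n\theta=0$ on $\partial\Omega$. Here $c,\kappa>0$ are constants, and $\mathbb V$ is a constant symmetric positive definite linear map on symmetric matrices. We assume

$$
W,\Phi\in C^3,\qquad W\ge0,\qquad W'',\ \Phi',\ \Phi''\ \text{are bounded}.\tag{2}
$$

The classical model is the case $W(\xi)=\frac12\mathbb C\xi:\xi$ and $\Phi(\xi)=-\mathbb B:\xi$.

**Known results.** In one dimension, Dafermos [5] and Dafermos–Hsiao [6] proved global regularity for large data in 1982. In two dimensions the following was known.

- Global smooth solutions exist for small data (Shibata [18]).
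- If the heat capacity grows like $\theta^\omega$, large data have very weak solutions for $\omega>0$ (Roubíček [15]) and regular solutions for a range of $\omega>\frac12$ (Gawinecki–Zajączkowski [11]).
- For constant heat capacity, the best large-data result I know of is due to Winkler [22] (2026), who describes global solvability as a standing open problem. He constructs global *generalized* solutions of the classical model, in which the heat equation is replaced by renormalized inequalities and an energy inequality. Their regularity and uniqueness are not established.

Let $\mathbb X_p(I)=W^{1,p}(I;L^p)\cap L^p(I;W^{2,p})$.

**Theorem 1.** *Assume (2) and let $4<p<\infty$. Let $u_0\in W^{2,p}$ and $v_0,\theta_0\in W^{2-2/p,p}$, with $\theta_0\ge0$ in $\Omega$ and $u_0=v_0=0$, $\partial_n\theta_0=0$ on $\partial\Omega$. Then (1) has a unique global solution with $(u,u_t,\theta)|_{t=0}=(u_0,v_0,\theta_0)$ and*
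$$u_t,\ \theta\in\mathbb X_p(0,T)\quad\text{for every }T<\infty .$$
*It satisfies $\theta\geq0$ and conserves total energy. The functions $u_t$, $\nabla u_t$, $\theta$ and $\nabla\theta$ are continuous on $\overline\Omega\times[0,\infty)$.*

This settles the large-data problem in the plane, without smallness, symmetry, isotropy or convexity assumptions.

### 1.2. Gases

Write $\dot f=f_t+u\cdot\nabla f$, where $u$ now denotes velocity. The Navier–Stokes–Fourier system for an ideal gas is

$$
\begin{aligned}
&\rho_t+\operatorname{div}(\rho u)=0,\qquad \rho\dot u=Lu-\nabla P,\\
&c_v\rho\dot\theta-\kappa\Delta\theta=Q-P\operatorname{div}u,
\end{aligned}\tag{3}
$$

with $u=0$ and $\partial_n\theta=0$ on $\partial\Omega$. Here
$$P=R\rho\theta,\qquad Lu=\mu\Delta u+(\mu+\lambda)\nabla\operatorname{div}u,\qquad Q=2\mu|Du|^2+\lambda(\operatorname{div}u)^2 .$$
All coefficients are constant, with $R,c_v,\kappa,\mu>0$ and $\mu+\lambda>0$.

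Fix $2<q<\infty$. We consider data
$$0\le\rho_0\in W^{1,q},\quad\rho_0\not\equiv0,\quad u_0\in H^2\cap H^1_0,\quad 0\le\theta_0\in H^2,\quad\partial_n\theta_0|_{\partial\Omega}=0,$$
such that $Lu_0-\nabla P_0$ and $\kappa\Delta\theta_0+Q_0$ belong to $\sqrt{\rho_0}\,L^2$. Vacuum is allowed.

Such data have a unique maximal strong solution on an interval $[0,T^*)$ (Cho–Kim [4]; see [21, Theorem 1.1] for this setting). On compact subintervals,

$$
\begin{gathered}
\rho\in C_tW^{1,q},\qquad u,\theta\in C_tH^2\cap L^2_tW^{2,q},\\
u_t,\theta_t\in L^2_tH^1,\qquad \sqrt\rho\,u_t,\ \sqrt\rho\,\theta_t\in L^\infty_tL^2 .
\end{gathered}\tag{4}
$$

**Known results.** Nash's conjecture of 1958 asks whether bounds on density and temperature prevent singularities; see Feireisl–Wen–Zhu [10]. In two dimensions, Fang–Zi–Zhang [8] proved that upper bounds on $\rho$ and $\theta$ suffice. Y. Wang [21, Theorem 1.2] proved, in the setting above, that

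$$
T^*<\infty\quad\Longrightarrow\quad\int_0^{T^*}\|\operatorname{div}u\|_\infty\,dt=\infty .\tag{5}
$$

A criterion involving only the density is known for planar *barotropic* flow [13]. Lei–Song [14] (2026) obtain global large solutions for heat conductivity $\kappa_0\theta^\alpha$ with $\alpha>0$ and a bulk viscosity that grows with $\rho$. Their assumptions exclude constant coefficients.

**Theorem 2.** *If $T^*<\infty$, then $\displaystyle\limsup_{t\uparrow T^*}\|\rho(t)\|_\infty=\infty$.*

This removes the temperature from the criterion of [8]. It also strengthens (5), since a finite integral in (5) bounds the density.

We do not prove that the density stays bounded, and we do not cover the endpoint $\mu+\lambda=0$, which [21] allows. The condition $\mu+\lambda>0$ holds for planar motions of every three-dimensional fluid with $2\mu+3\lambda\ge0$.

### 1.3. The method

Our starting point is the a priori estimate of Roubíček and Tomassetti [16]. They test the heat equation with a weight smaller than $1$, so that the dissipation, which cancels in the total energy balance, becomes visible. They use the constant weight $\frac12$, followed by decreasing temperature-dependent weights of Boccardo–Gallouët type [2].

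Such weights leave the adiabatic term uncancelled. In [16] it is controlled by assuming that the thermal stress grows at most like the square root of the energy density. In (1) and (3) the thermal stress grows linearly.

We instead let the weight depend on the time remaining until a putative singularity at $T$:
$$\big(1+\gamma(T-t)\theta\big)^{-2}.$$
This time dependence exactly compensates the adiabatic loss. The resulting estimate is scale invariant and summable over dyadic time scales, and in two dimensions it rules out blow-up.

Time-independent concave renormalizations of the temperature are standard [9, 22]. So is the ODE $y'=-\gamma y^2$ behind our weight, as a barrier for lower temperature bounds (see, for example, [14]).

## 2. A monotonicity formula and quiet times

Let $0<T<\infty$ and $k,\gamma>0$. Suppose that $\rho,b,\theta,G$ satisfy, on $\Omega\times(0,T)$,

$$
\begin{gathered}
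\rho_t+\operatorname{div}(\rho b)=0,\qquad 0\le\rho\le\bar\rho,\qquad \int\rho=m>0,\\
\theta\ge0,\qquad\int\rho\theta\le M,\qquad b|_{\partial\Omega}=0,\qquad\partial_n\theta|_{\partial\Omega}=0,\\
\rho(\theta_t+b\cdot\nabla\theta)-k\Delta\theta+\gamma\rho\theta^2\ \ge\ G\ \ge\ 0 .
\end{gathered}\tag{H}
$$

On each $[0,T']$ with $T'<T$ we assume $\theta\in L^\infty_{t,x}\cap H^1_tL^2\cap L^2_tH^2$, $\rho\in H^1_{t,x}$ and $b\in L^\infty_tH^2$.

Let $h(\theta,t)$ be smooth with $h_\theta\ge0$. Multiplying the last line of (H) by $h_\theta$ and using the continuity equation gives

$$
\frac d{dt}\int\rho h\ \ge\ \int\big(h_\theta G-kh_{\theta\theta}|\nabla\theta|^2\big)+\int\rho\,\big(h_t-\gamma\theta^2h_\theta\big).\tag{6}
$$

**Lemma 3.** *With $s=T-t$,*
$$
\int_0^T\!\!\int\left(\frac{G}{(1+\gamma s\theta)^2}+\frac{2k\gamma s\,|\nabla\theta|^2}{(1+\gamma s\theta)^3}\right)dt\le M.\tag{7}
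$$

*Proof.* Take $h=\theta/(1+\gamma s\theta)$. Then
$$h_\theta=(1+\gamma s\theta)^{-2},\qquad h_{\theta\theta}=-2\gamma s(1+\gamma s\theta)^{-3},\qquad h_t=\gamma\theta^2h_\theta .$$
The last integral in (6) vanishes. Integrate in time and use $0\le\int\rho h\le M$. ∎

The dimension enters through Trudinger's inequality [20]:

$$
\|f\|_r\le C\sqrt r\,\|f\|_{H^1},\qquad 2\le r<\infty.\tag{8}
$$

Put $\langle f\rangle=m^{-1}\int\rho f$. By Poincaré's inequality, $\langle f\rangle$ differs from the ordinary mean of $f$ by at most $C\|\nabla f\|_2$. Hence

$$
\|f-\langle f\rangle\|_{H^1}\le C\|\nabla f\|_2 .\tag{9}
$$

Expanding the exponential and using (8) and (9), we find $\alpha,C>0$, depending only on $\Omega,\bar\rho,m$, such that for every $\delta>0$

$$
\|\nabla f\|_2^2\le\delta\quad\Longrightarrow\quad\int\exp\frac{\alpha|f-\langle f\rangle|^2}{\delta}\le C.\tag{10}
$$

For large integers $j$ we write
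$$\Lambda=2^j,\qquad I_j=\Big(T-\frac2\Lambda,\ T-\frac1\Lambda\Big),\qquad H=H_j(t)=\{x:\theta(x,t)>3\Lambda\}.$$

**Proposition 4 (quiet times).** *Assume (H). There are an infinite set $J\subset\mathbb N$ and measurable sets $E_j\subset I_j$ with $|E_j|\ge\frac12|I_j|$ such that, as $j\to\infty$ in $J$ and uniformly in $t\in E_j$,*

$$
\int_{\Omega\setminus H}G\,dx=o\Big(\frac\Lambda j\Big),\tag{11}
$$

$$
\int_H\big(G^r+\theta^2\big)\,dx=o(1)\qquad\text{for each fixed }r\in(0,1).\tag{12}
$$

*Proof.* For $t\in I_j$ put $z=\theta/\Lambda$ and
$$
A_j(t)=\int\left(\frac{G}{\Lambda(1+z)^2}+\frac{|\nabla z|^2}{(1+z)^3}\right),\qquad
B_j(t)=\int\left(\frac{G}{\Lambda(1+z)}+\frac{|\nabla z|^2}{(1+z)^2}\right).
$$
Let $a_j=\Lambda\int_{I_j}A_j\,dt$ be the average of $A_j$ over $I_j$.

On $I_j$ we have $1+\gamma s\theta\le(1+2\gamma)(1+z)$ and $s|\nabla\theta|^2\ge\Lambda|\nabla z|^2$. The intervals $I_j$ are disjoint, so (7) gives $\sum_ja_j<\infty$. Since $\sum_j1/j=\infty$, there is an infinite set $J$ along which
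$$\varepsilon_j:=4ja_j+1/j\longrightarrow0 .$$

Next apply (6) on $I_j$ with $h=\Lambda\log(1+\theta/\Lambda)$. Here $0\le h\le\theta$ and $\theta^2h_\theta\le\Lambda\theta$. Therefore
$$\min(1,k)\,\Lambda\int_{I_j}B_j\,dt\le M+\gamma\Lambda M|I_j|=(1+\gamma)M .$$
So the average of $B_j$ is at most a constant $\beta>0$ independent of $j$. By Chebyshev's inequality, the set
$$E_j=\{t\in I_j:\ A_j(t)\le\varepsilon_j/j,\ \ B_j(t)\le4\beta\}$$
has measure at least $\frac12|I_j|$.

Fix $t\in E_j$. Outside $H$ we have $1+z\le4$, so $\int_{\Omega\setminus H}G\,dx\le16\varepsilon_j\Lambda/j$. This proves (11).

To estimate $|H|$, let $f=1-(1+z)^{-1/2}$. Then $H=\{f>\frac12\}$ and $\|\nabla f\|_2^2\le\varepsilon_j/j$. Also $\langle f\rangle\le\langle z\rangle\le M/(m\Lambda)\le\frac14$ for large $j$. By (10),
$$|H|\le C\exp\Big(-\frac{\alpha j}{16\varepsilon_j}\Big).$$
Since $\varepsilon_j\to0$, it follows that

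$$
\Lambda^N|H|\to0\qquad\text{for every fixed }N.\tag{13}
$$

Now let $g=\log(1+z)$. It satisfies $\|\nabla g\|_2^2\le4\beta$ and $0\le\langle g\rangle\le\frac14$. By (10), $\int(1+z)^\ell=\int e^{\ell g}\le C_\ell$ for every finite $\ell>0$. Hölder's inequality then gives
$$\int_H\theta^2\,dx\le C\Lambda^2|H|^{1/2}$$
and
$$
\int_HG^r\,dx\le\Big(\int\frac G{1+z}\Big)^r\Big(\int_H(1+z)^{\frac r{1-r}}dx\Big)^{1-r}\le C_r\Lambda^r|H|^{\frac{1-r}2}.
$$
Both right-hand sides tend to zero by (13). ∎

## 3. Proof of Theorem 1

Put $v=u_t$ and $k=\kappa/c$. Let $\mathcal A=-\operatorname{div}(\mathbb VD\,\cdot)$ with Dirichlet conditions. System (1) becomes
$$v_t+\mathcal Av=\operatorname{div}F,\qquad\theta_t-k\Delta\theta=f,$$
where
$$F=W'(Du)+\theta\Phi'(Du),\qquad cf=\mathbb VDv:Dv+\theta\Phi'(Du):Dv .$$

### Linear facts

The operator $\mathcal A$ is strongly elliptic. By Korn's inequality it is positive and self-adjoint on $L^2$, with form domain $H^1_0$. We use the following standard facts, whose constants are uniform over time intervals $I$ of bounded length.

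**(L1)** The operators $\partial_t+\mathcal A$ (Dirichlet) and $\partial_t-k\Delta$ (Neumann) have maximal $L^s_tL^r_x$ regularity for $1<r,s<\infty$ [7]. In particular, a source in $L^p(\Omega\times I)$ and a compatible initial value in $W^{2-2/p,p}$ give a unique solution in $\mathbb X_p(I)$, with the corresponding bound. For $p>4$,
$$\mathbb X_p(I)\hookrightarrow C(\bar I;W^{2-2/p,p})\hookrightarrow C(\bar I;C^1(\overline\Omega)),$$
uniformly in $I$ for functions that vanish initially.

**(L2)** For $1<r<\infty$, the map $\mathcal A:W_0^{1,r}\to W^{-1,r}$ is an isomorphism, and the domain of $\mathcal A^{1/2}$ in $L^r$ is $W^{1,r}_0$. The domain of $\mathcal A^{1/3}$ in $L^2$ is $H^{2/3}_0$. See [1, 17].

**(L3)** If $\phi_t+\mathcal A\phi=\operatorname{div}F$ and $\phi$ vanishes initially, then
$$\|\nabla\phi\|_{L^s(I;L^r)}\le C\|F\|_{L^s(I;L^r)}\qquad(1<r,s<\infty).$$
This is (L1) applied to $\mathcal A^{-1/2}\phi$. Indeed, $\mathcal A^{-1/2}\operatorname{div}$ is bounded on $L^r$ by (L2) and duality.

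**(L4)** The Neumann heat semigroup satisfies $\|e^{tk\Delta}\|_{L^a\to L^b}\le Ct^{-(1/a-1/b)}$ for $1\le a\le b\le\infty$ and bounded $t>0$.

### Step 1. Local solution and energy

Consider pairs $(v,\theta)\in\mathbb X_p(0,\tau)$ that have the prescribed initial values and lie within distance $1$ of the solution of the homogeneous linear equations. Set $u=u_0+\int_0^tv\,dt'$.

By (2) and the embeddings in (L1), the map $(v,\theta)\mapsto(\operatorname{div}F,f)$ is bounded and Lipschitz from this set into $L^\infty(0,\tau;L^p)$, uniformly for $\tau\le1$. Passing to $L^p(0,\tau;L^p)$ gains a factor $\tau^{1/p}$. The contraction principle therefore gives a unique local solution, with a lifespan bounded below in terms of the norms of the data.

Let $[0,T)$ be the maximal interval of existence, and suppose $T<\infty$. It suffices to prove $v,\theta\in\mathbb X_p(0,T)$, because the solution could then be continued past $T$.

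The coefficient $\Phi'(Du):Dv$ is bounded on compact subintervals of $[0,T)$, so the maximum principle gives $\theta\ge0$. Testing the two equations with $v$ and $1$ shows that
$$\int\big(\tfrac12|v|^2+W(Du)+c\theta\big)$$
is constant. Since $W\ge0$ and $W''$ is bounded, $|W'|^2\le CW$. Thus

$$
\|v\|_2+\|W'(Du)\|_2+\|\theta\|_1\le C\quad\text{on }[0,T).\tag{14}
$$

By Young's inequality there is $\delta>0$ such that

$$
f\ge\delta|Dv|^2-C\theta^2,\qquad|f|\le C\big(|Dv|^2+\theta^2\big).\tag{15}
$$

Hence (H) holds with $\rho=1$, $b=0$, $G=\delta|Dv|^2+\theta^2$ and a suitable $\gamma$.

### Step 2. The data at a quiet time are small in a scale-invariant sense

Take $t_0\in E_j$ and put $\tau=T-t_0<2/\Lambda$. Below, constants are independent of $j$, and $o(1)$ refers to $j\to\infty$ in $J$. Proposition 4 with $r=\frac34$ gives, at time $t_0$,

$$
\tau\|\theta(t_0)\|_2^2=o(1),\qquad\tau\int_{\Omega\setminus H}|Dv|^2dx=o(1),\qquad\int_H|Dv|^{3/2}dx\le C.\tag{16}
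$$

Write $v(t_0)=v_1+v_2$, where $v_1,v_2\in H^1_0$ solve
$$\mathcal Av_1=-\operatorname{div}\big(\mathbf 1_{\Omega\setminus H}\mathbb VDv(t_0)\big),\qquad\mathcal Av_2=-\operatorname{div}\big(\mathbf 1_H\mathbb VDv(t_0)\big).$$
By (L2) and (16), $\tau\|\nabla v_1\|_2^2=o(1)$ and $\|v_2\|_{W^{1,3/2}}\le C$. Since $W_0^{1,3/2}\hookrightarrow H_0^{2/3}$, we get $\|\mathcal A^{1/3}v_2\|_2\le C$. Together with (14), this also gives $\|v_1\|_2\le C$.

The spectral theorem yields
$$\|\nabla e^{-t\mathcal A}v_1\|_2\le C\|\nabla v_1\|_2,\qquad\int_0^\infty\|\nabla e^{-t\mathcal A}v_1\|_2^2\,dt\le C\|v_1\|_2^2,$$
and $\|\nabla e^{-t\mathcal A}v_2\|_2\le Ct^{-1/6}$. Consequently

$$
\tau\int_0^\tau\|\nabla e^{-t\mathcal A}v(t_0)\|_2^4\,dt\le C\tau\|\nabla v_1\|_2^2+C\tau^{4/3}=o(1).\tag{17}
$$

### Step 3. The smallness persists up to $T$

For $t_0\le t<T$ define
$$N_v(t)=\tau^{1/4}\|\nabla v\|_{L^4(t_0,t;L^2)},\qquad N_\theta(t)=\tau^{1/4}\|\theta\|_{L^4(t_0,t;L^2)},\qquad N=N_v+N_\theta .$$
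By (L3), (14) and (17),
$$N_v\le o(1)+C\tau^{1/2}+CN_\theta .$$

For $\theta$ we use Duhamel's formula and (L4) from $L^1$ to $L^2$. The kernel $t^{-1/2}$ has norm $C\tau^{1/4}$ in $L^{4/3}(0,\tau)$. Young's convolution inequality, (15) and (16) give
$$N_\theta\le\tau^{1/2}\|\theta(t_0)\|_2+C\tau^{1/2}\|f\|_{L^2(t_0,t;L^1)}\le o(1)+CN^2 .$$

Thus $N\le\eta_j+C_*N^2$ on $[t_0,T)$, where $0<\eta_j\to0$ and $C_*$ is independent of $j$. Fix $j$ with $4C_*\eta_j<1$. The function $N$ is continuous, vanishes at $t_0$, and cannot take the value $2\eta_j$. Hence $N<2\eta_j$ on $[t_0,T)$. By (15),
$$f\in L^2(0,T;L^1).$$

### Step 4. Bootstrap

Write $\Omega_t=\Omega\times(0,t)$. We claim that, for $2\le r<\infty$,

$$
\theta\in L^r(\Omega_T)\quad\Longrightarrow\quad\nabla v\in L^r(\Omega_T)\ \text{ and }\ f\in L^{r/2}(\Omega_T).\tag{18}
$$

Indeed, $|F|\le C(1+|\nabla u|+\theta)$, and $\nabla e^{-t\mathcal A}v_0$ is bounded by (L1). Let $y(t)=\|\nabla v\|_{L^r(\Omega_t)}^r$. Then (L3) gives
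$$y(t)\le C+C\int_0^t\|\nabla u\|_r^r\,dt'\le C+C\int_0^ty\,dt' .$$
Gronwall's lemma and (15) prove (18).

Now apply Duhamel's formula, (L4) and Young's convolution inequality three times. The contribution of $\theta_0$ is bounded.

1. Since $f\in L^2_tL^1_x$ and $t^{-2/3}\in L^{6/5}(0,T)$, we get $\theta\in L^3(\Omega_T)$. By (18), $f\in L^{3/2}(\Omega_T)$.
2. Since $t^{-7/15}\in L^{15/8}(0,T)$, we get $\theta\in L^5(\Omega_T)$. By (18), $f\in L^{5/2}(\Omega_T)$.
3. Since $t^{-2/5}\in L^{5/3}(0,T)$, we get $\theta\in L^\infty(\Omega_T)$.

Taking $r=2p$ in (18) gives $f\in L^p(\Omega_T)$, so $\theta\in\mathbb X_p(0,T)$.

Finally, (2) and the bound on $\theta$ give $|\operatorname{div}F|\le C(|\nabla^2u|+|\nabla\theta|)$. By (L1),
$$\|v\|_{\mathbb X_p(0,t)}^p\le C+C\int_0^t\|\nabla^2u\|_p^p\,dt'\le C+C\int_0^t\|v\|_{\mathbb X_p(0,t')}^p\,dt' .$$
Gronwall's lemma gives $v\in\mathbb X_p(0,T)$. This contradicts the maximality of $T$, so $T=\infty$. The continuity assertions follow from (L1). ∎

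## 4. Proof of Theorem 2

Suppose that $T:=T^*<\infty$ and $\rho\le\bar\rho$ on $\Omega\times[0,T)$. We will contradict (5).

Steps 1, 3 and 4 use known tools: Hoff's material-derivative estimates [12] and the velocity decomposition of Sun–Wang–Zhang [19], combined much as in [21]. That paper relies on a bound for $\int_0^T\|\nabla u\|_2^2\,dt$, obtained from its hypothesis on $\operatorname{div}u$. We have no such bound, and Proposition 4 replaces it in Step 2.

### Preliminaries

The mass $m=\int\rho$ and the total energy are conserved. Testing the heat equation with $\min(\theta,0)$ and using Gronwall's lemma shows that $\theta\ge0$. Hence $\int\rho\theta\le M$.

In two dimensions $Q\ge(\mu+\lambda)(\operatorname{div}u)^2$. Therefore
$$P|\operatorname{div}u|\le\frac Q2+\frac{R^2\bar\rho}{2(\mu+\lambda)}\rho\theta^2 .$$
So (H) holds with $b=u$, $k=\kappa/c_v$ and
$$G=\frac Q{2c_v}+\rho\theta^2,\qquad\gamma=1+\frac{R^2\bar\rho}{2c_v(\mu+\lambda)} .$$
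Moreover, $Q+P|\operatorname{div}u|\le CG$ pointwise.

Let
$$a(\phi,\psi)=\int\big(\mu\nabla\phi:\nabla\psi+(\mu+\lambda)\operatorname{div}\phi\,\operatorname{div}\psi\big).$$
Since $u\in H^1_0$, we have $\int Q=a(u,u)$. Thus
$$y:=1+\|G\|_1\ \simeq\ 1+\|\nabla u\|_2^2+\|\sqrt\rho\,\theta\|_2^2 .$$

We use the following estimates ([19]; see [21, Proposition 2.1 and Lemma 2.2]). For $\phi$ vanishing on $\partial\Omega$ and $1<r<\infty$,

$$
\begin{gathered}
\|\phi\|_{W^{2,r}}\le C\|L\phi\|_r,\\
L\phi=\nabla f\ \Longrightarrow\ \|\nabla\phi\|_r\le C\|f\|_r\ \text{ and }\ \|\nabla\phi\|_{BMO}\le C\|f\|_\infty .
\end{gathered}\tag{19}
$$

For $f\in W^{1,q}$,

$$
\|f\|_\infty\le C\big(1+\|f\|_{BMO}\log(e+\|f\|_{W^{1,q}})\big).\tag{20}
$$

Here the $BMO$ norm includes the $L^2$ norm.

Let $U$ solve $LU=\nabla P$ with $U|_{\partial\Omega}=0$, and put $w=u-U$. Then $Lw=\rho\dot u$. Define
$$X=e+\|\sqrt\rho\,\dot u\|_2^2+\|\nabla\theta\|_2^2 .$$
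By (9), (19) and Sobolev embedding,

$$
\begin{gathered}
\|w\|_{H^2}\le C\|\sqrt\rho\,\dot u\|_2,\qquad\|\theta\|_{H^1}\le C(1+\|\nabla\theta\|_2),\\
\|\theta\|_4^2+\|\nabla u\|_4^2+\|G\|_2\le CX .
\end{gathered}\tag{21}
$$

We also need two inequalities of Brezis–Wainger type [3]:

$$
\int|f|\,G\le C\|f\|_{H^1}\,y\sqrt{\log X},\qquad\|u\|_\infty^2\le Cy\log X .\tag{22}
$$

To prove them, take $r=2\log X\ge2$. The first follows from (8), (21) and
$$\int|f|G\le\|f\|_r\,\|G\|_1^{1-2/r}\|G\|_2^{2/r}.$$
For the second, compare $u(x)$ with its mean over $\Omega\cap B_\ell(x)$, where $0<\ell\le1$. Morrey's inequality gives
$$\|u\|_\infty\le C\ell^{-2/r}\|u\|_r+C\ell^{1/2}\|\nabla u\|_4 .$$
Choose $\ell=1/X$ and use (8) and (21).

### Step 1. A Riccati inequality with one logarithm

We have $a(w,u_t)=-\int\rho\dot u\cdot u_t$ and $a(w,U_t)=\int P_t\operatorname{div}w$. The pressure satisfies
$$P_t=-\operatorname{div}(Pu)+\frac R{c_v}\big(\kappa\Delta\theta+Q-P\operatorname{div}u\big).$$
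Integrating by parts with the boundary conditions gives
$$
\begin{aligned}
\frac12\frac d{dt}a(w,w)+\|\sqrt\rho\,\dot u\|_2^2={}&\int\rho\dot u\cdot(u\cdot\nabla u)+\int\Big(\frac{R\kappa}{c_v}\nabla\theta-Pu\Big)\cdot\nabla\operatorname{div}w\\
&-\frac R{c_v}\int(Q-P\operatorname{div}u)\operatorname{div}w .
\end{aligned}
$$
By (21) and (22), the right-hand side is at most $C\|\sqrt\rho\,\dot u\|_2\big(\|\nabla\theta\|_2+y\sqrt{\log X}\big)$. Hence
$$\frac d{dt}a(w,w)+\|\sqrt\rho\,\dot u\|_2^2\le C_1\|\nabla\theta\|_2^2+Cy^2\log X .$$

Next test the heat equation with $\theta$. The source contributes at most
$$C\int\theta G\le C(1+\|\nabla\theta\|_2)\,y\sqrt{\log X}.$$
It follows that
$$\frac d{dt}\int\rho\theta^2+k\|\nabla\theta\|_2^2\le Cy^2\log X .$$

Define
$$Y=e+a(w,w)+\frac{C_1+1}k\int\rho\theta^2 .$$
Since $\|\nabla U\|_2\le C\|\sqrt\rho\,\theta\|_2$, we have $Y\simeq y$. The two differential inequalities give $Y'+X\le C_2Y^2\log X$. Using $\log X\le\log(2C_2Y^2)+X/(2C_2Y^2)$, we obtain

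$$
Y'+\tfrac12X\le C_3Y^2\log Y.\tag{23}
$$

### Step 2. $Y$ is bounded

Suppose instead that $Y(t_n)\to\infty$ for some $t_n\uparrow T$. Put
$$\Psi(\eta)=\int_\eta^\infty\frac{d\xi}{\xi^2\log\xi}\ \ge\ \frac1{2\eta\log(2\eta)}\qquad(\eta\ge e).$$
Divide (23) by $Y^2\log Y$, integrate over $(t,t_n)$, and let $n\to\infty$. This gives

$$
\Psi(Y(t))+\frac12\int_t^T\frac X{Y^2\log Y}\,dt'\le C_3(T-t).\tag{24}
$$

On $I_j$, the first term in (24) yields $Y\log(2Y)\ge\Lambda/(4C_3)$. Either $Y\ge\Lambda$ or $\log(2Y)\le j+1$. In both cases,

$$
Y(t)\ge c_0\,\frac\Lambda j\qquad\text{for all }t\in I_j,\tag{25}
$$

with $c_0>0$ independent of $j$.

The second term in (24) yields $\int_{I_j}XY^{-3}\,dt\le4C_3|I_j|$. Since $|E_j|\ge\frac12|I_j|$, we can choose $t_j\in E_j$ at which $X\le8C_3Y^3$ and (21) holds. Then $\|G\|_2\le CY^3$ at $t_j$. By Hölder's inequality and (12),
$$\int_HG\,dx\le\Big(\int_HG^{10/11}dx\Big)^{11/12}\|G\|_2^{1/6}\le CY^{1/2}\qquad\text{at }t_j .$$

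Together with (11) and $Y\simeq y$, this gives
$$Y(t_j)\le C+o(\Lambda/j)+CY(t_j)^{1/2}.$$
Since $\Lambda/j\to\infty$, we conclude that $Y(t_j)=o(\Lambda/j)$ along $J$. This contradicts (25).

So $Y$ is bounded. Integrating (23), we obtain

$$
\sup_{t<T}y(t)+\int_0^TX\,dt<\infty.\tag{26}
$$

### Step 3. Material derivatives

Let $S(u)=2\mu Du+\lambda(\operatorname{div}u)I$ and $\sigma=S(u)-PI$, so that $\rho\dot u=\operatorname{div}\sigma$. Applying $\partial_t+\operatorname{div}(u\,\cdot)$ gives, with summation over repeated indices,

$$
\partial_t(\rho\dot u_i)+\operatorname{div}(\rho\dot u_iu)=\partial_l\big(\dot\sigma_{il}+\sigma_{il}\operatorname{div}u-\sigma_{ih}\partial_hu_l\big).\tag{27}
$$

We have $(\partial_lu_i)^{\displaystyle\cdot}=\partial_l\dot u_i-\partial_lu_h\,\partial_hu_i$ and $\dot P=R\rho\dot\theta-P\operatorname{div}u$. Hence the bracket in (27) equals
$$S(\dot u)-R\rho\dot\theta\,I+O\big(|\nabla u|^2+\theta|\nabla u|\big).$$

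By (4), on compact subintervals of $[0,T)$ we have $\dot u\in L^2_tH^1_0$ and $\rho_t\in L^\infty_tL^q$, and (27) holds in $L^2_tH^{-1}$. Mollification in time therefore justifies testing (27) with $\dot u$. Using (21), we get

$$
\frac d{dt}\|\sqrt\rho\,\dot u\|_2^2+\mu\|\nabla\dot u\|_2^2\le C_4\|\sqrt\rho\,\dot\theta\|_2^2+CX^2.\tag{28}
$$

Next test the heat equation with $\dot\theta$. We use the identities
$$-\int\dot\theta\,\Delta\theta=\frac12\frac d{dt}\|\nabla\theta\|_2^2+O\Big(\int|\nabla u||\nabla\theta|^2\Big),$$
$$\int Q\dot\theta=\frac d{dt}\int Q\theta-\int\theta\,(\dot Q+Q\operatorname{div}u).$$
Elliptic regularity for the Neumann problem and (21) give

$$
\|\theta\|_{H^2}\le C\big(\|\sqrt\rho\,\dot\theta\|_2+X\big).\tag{29}
$$

Also $|\dot Q|\le C|\nabla u|(|\nabla\dot u|+|\nabla u|^2)$. By (21), (26), (29) and Ladyzhenskaya's inequality, the error terms satisfy
$$
\begin{aligned}
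\int|\nabla u||\nabla\theta|^2&\le C\|\nabla\theta\|_2\|\theta\|_{H^2}\le CX^{1/2}\big(\|\sqrt\rho\,\dot\theta\|_2+X\big),\\
\int\theta\,|\dot Q+Q\operatorname{div}u|&\le CX\|\nabla\dot u\|_2+CX^2,\\
\int P|\operatorname{div}u||\dot\theta|&\le CX\|\sqrt\rho\,\dot\theta\|_2 .
\end{aligned}
$$
Thus $Z=\kappa\|\nabla\theta\|_2^2-2\int Q\theta$ satisfies

$$
Z'+c_v\|\sqrt\rho\,\dot\theta\|_2^2\le CX\|\nabla\dot u\|_2+CX^2.\tag{30}
$$

By (22) and (26), $\int Q\theta\le C\sqrt{X\log X}$. So for a sufficiently large constant $C_5$,
$$V:=\|\sqrt\rho\,\dot u\|_2^2+\frac{C_4+1}{c_v}Z+C_5\ \simeq\ X .$$
Combining (28) and (30) gives
$$V'+\frac\mu2\|\nabla\dot u\|_2^2+\|\sqrt\rho\,\dot\theta\|_2^2\le CX^2\le CXV .$$
Since $X\in L^1(0,T)$ by (26), Gronwall's lemma bounds $V$. With (29) we conclude that

$$
\int_0^T\big(\|\dot u\|_{H^1}^2+\|\theta\|_{H^2}^2\big)\,dt<\infty.\tag{31}
$$

### Step 4. The velocity gradient

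Put
$$g=1+\|\rho\dot u\|_q+\|\theta\|_{W^{1,q}},\qquad\Gamma=e+\|\nabla\rho\|_q .$$
By (31), $g\in L^2(0,T)$. From (19),
$$\|w\|_{W^{2,q}}+\|\nabla U\|_{BMO}\le Cg,\qquad\|U\|_{W^{2,q}}\le Cg\Gamma .$$
Applying (20) to $\nabla U$ gives
$$\|\nabla u\|_\infty\le Cg\log(e+g\Gamma)\le Cg^2\log\Gamma .$$

Differentiating the continuity equation and estimating in $L^q$, we find
$$\Gamma'\le C\|\nabla u\|_\infty\Gamma+C\bar\rho\,\|\nabla^2u\|_q\le Cg^2\,\Gamma\log\Gamma .$$
Hence $\log\log\Gamma$ is bounded on $[0,T)$. It follows that $\int_0^T\|\nabla u\|_\infty\,dt<\infty$, which contradicts (5). ∎
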